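\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QEDB}{\hfill\ensuremath{\square}\medskip}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\SF}{\mathrm{SF}}
\newcommand{\euc}{\mathrm{euc}}

\begin{document}

\title[Collapsing cscK metrics on minimal models]{The collapsing of constant scalar curvature K\"ahler metrics on minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform gradient estimates for the constant scalar curvature K\"ahler metrics near the canonical class of a compact K\"ahler manifold with semiample canonical bundle. We also construct a bounded auxiliary function whose Laplacian dominates their Ricci curvature. As an application, we prove the conjecture of Jian, Shi and Song: these metrics converge to the twisted K\"ahler-Einstein metric of the canonical model, smoothly away from the singular fibres and globally in the Gromov-Hausdorff topology.
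\end{abstract}

\maketitle

\section{Introduction}

Constant scalar curvature K\"ahler (cscK) metrics are the natural replacement for K\"ahler-Einstein metrics in a general K\"ahler class. Using the work of Chen-Cheng \cite{CC}, Jian-Shi-Song \cite{JSS} showed that a manifold with semiample canonical bundle carries cscK metrics in the K\"ahler classes close to the canonical class. They conjectured that, as the class tends to the canonical one, these metrics converge to the twisted K\"ahler-Einstein metric of Song-Tian \cite{ST} on the canonical model. The corresponding questions for Ricci-flat metrics and for the K\"ahler-Ricci flow have a large literature; see Tosatti \cite{To}, Tosatti-Weinkove-Yang \cite{TWY}, Song-Tian-Zhang \cite{STZ}, Hein-Tosatti \cite{HT}, Hein-Lee-Tosatti \cite{HLT} and Lee-Tosatti-Zhang \cite{LTZ}. In those problems the equation supplies a Schwarz lemma and a Bochner inequality. A cscK metric satisfies a fourth order equation, which gives no lower bound for the Ricci curvature.

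Let $(M,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$ with $K_M$ semiample, and let $\kappa$ be its Kodaira dimension. Put $m=n-\kappa$. A large multiple of $K_M$ defines a holomorphic map $\Phi:M\to B\subset\mathbb P^N$ with connected fibres $M_b$ onto the canonical model $B$. Let $S\subset B$ be the union of the singular points of $B$ and the critical values of $\Phi$, and put $B^\circ=B\setminus S$, $M^\circ=\Phi^{-1}(B^\circ)$. We identify functions and forms on $B$ with their pull-backs. Let $\chi\in-2\pi c_1(M)$ be the appropriate multiple of the Fubini-Study form, and let $\Omega$ be a volume form with $\ddb\log\Omega=\chi$.

By \cite{ST} (see also \cite[Section 5]{To2}), there is a unique bounded $\chi$-plurisubharmonic function $\varphi_\can$ on $B$ such that $\omega_\can=\chi+\ddb\varphi_\can$ satisfies
\begin{equation}\label{ST}
\binom n\kappa V_0\,\omega_\can^\kappa=e^{\varphi_\can}\Phi_*\Omega\quad\text{on }B^\circ,\qquad V_0=\int_{M_b}\omega_0^m .
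\end{equation}
On $B^\circ$ the form $\omega_\can$ is a smooth K\"ahler metric, called the twisted K\"ahler-Einstein metric. We write $(Z,d_\can)$ for the metric completion of $(B^\circ,\omega_\can)$.

For small $t>0$, let
\[
\omega_t=\chi+t\omega_0+\ddb\varphi_t
\]
be the cscK metric of \cite{JSS}, and let $R_t$ be its scalar curvature. It solves
\begin{equation}\label{cscK}
\omega_t^n=t^me^{F_t}\Omega,\qquad \Delta_{\omega_t}F_t=-R_t-\tr_{\omega_t}\chi .
\end{equation}
If $\kappa=0$, then $\omega_t$ is $t$ times a fixed Ricci-flat metric, so we assume $\kappa\geq1$. Our main result confirms the conjecture of \cite{JSS}.

\begin{thm}\label{main}
With the notation above, the following hold as $t\to0$.
\begin{enumerate}
\item $\omega_t\to\omega_\can$ and $\Ric(\omega_t)\to-\omega_\can$ in $C^\infty_{loc}(M^\circ)$. For each $b\in B^\circ$, the metrics $t^{-1}\omega_t|_{M_b}$ converge smoothly to the Ricci-flat metric in the class $[\omega_0|_{M_b}]$.
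\item The space $Z$ is compact, and $(M,\omega_t)\to(Z,d_\can)$ in the Gromov-Hausdorff topology.
\end{enumerate}
\end{thm}

\begin{rem}
When $\kappa=n$, local smooth convergence was proved by W. Liu \cite{WL}. For general $\kappa$, Guo-Jian-Shi-Song \cite{GJSS} bounded the potentials, volume forms and diameters, and deduced Gromov-Hausdorff precompactness. This is the best earlier result we know of, and we use their bounds. Fine \cite{Fi} constructed adiabatic cscK metrics on certain fibred surfaces without singular fibres. The recent estimates of Li-Wang-Zheng \cite{LWZ} for metrics and of Guo-Song-Sturm \cite{GSS} for distance functions concern a fixed K\"ahler class, whereas here the volume tends to zero when $\kappa<n$.
\end{rem}

Theorem \ref{main} rests on the following estimates, which hold on all of $M$, including the singular fibres.

\begin{thm}\label{aux}
There are constants $c,C>0$ and smooth functions $\Psi_t$ on $M$ such that, for all small $t$,
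\begin{gather}
\chi\leq C\omega_t,\qquad |\nabla F_t|_{\omega_t}\leq C,\qquad 0\leq\Psi_t\leq C,\label{aux1}\\
\Delta_{\omega_t}\Psi_t\geq|\Ric(\omega_t)|^2_{\omega_t}+c|\nabla\Psi_t|_{\omega_t}^2-C.\label{aux2}
\end{gather}
\end{thm}

\begin{rem}
Part of our argument resembles the work of Liu-Zhang \cite{LZ} on conical Monge-Amp\`ere equations, which builds on Sz\'ekelyhidi-Tosatti \cite{SzT} and Guenancia-P\u aun \cite{GP}. There, a bounded auxiliary function absorbs the unbounded curvature of a family of metrics. This gives a gradient estimate for a parabolic flow that is uniform in the family, and the regularity of the weak initial datum is then read off from the flow. Here $\Psi_t$ is the auxiliary function, the flow is the heat flow of $\omega_t$, and the weak datum is a cut-off of the distance function of $\omega_\can$.

We borrow the quantity $e^{F/2}|\nabla F|^2$ and the scheme of integral trace estimates from \cite{CC}; see \cite{BJT} for related estimates in degenerating classes. Section 3 adapts arguments of \cite{To,TWY}. Inequality \eqref{aux2} is a Kato-type bound in the sense of \cite{CMT}, and heat flow arguments of the kind used in Section 5 appear in the study of singular K\"ahler-Einstein metrics \cite{Sz}. For the higher order estimates we use an energy method in place of the asymptotic expansions of \cite{HT,HLT}.
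\end{rem}

Section 2 contains the proof of Theorem \ref{aux} and the gradient estimate for the heat flow. In Section 3 we identify the limit and prove locally uniform convergence of the metrics. Section 4 gives the higher order estimates, and Section 5 completes the proof of Theorem \ref{main}.

\section{The uniform gradient estimates}

We drop the index $t$ from $\omega,\varphi,F,R,\Psi$. Constants are independent of $t$. We write $\Delta=\tr_\omega\ddb$, and normalize lengths so that $|\nabla w|^2=g^{i\bar j}w_iw_{\bar j}$ for real $w$. Put
\[
h=\tr_\omega\chi,\qquad H=h+1,\qquad h_0=t\tr_\omega\omega_0,\qquad d\mu=\frac{\omega^n}{\int_M\omega^n}.
\]
Then
\begin{equation}\label{basic}
R_{i\bar j}=-\chi_{i\bar j}-F_{i\bar j},\qquad \Delta F=-R-h,\qquad \Delta\varphi=n-h-h_0 .
\end{equation}
The volume $\int_M\omega^n$ is comparable to $t^m$. The number $R$ is a ratio of intersection numbers; it lies in $[-n,0]$ and is a rational function of $t$. We normalize $\varphi$ by $\int(F-\varphi)d\mu=0$.

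We quote two results. The first is the bound of Guo-Jian-Shi-Song \cite{GJSS} for the potentials and volume forms: for all small $t$,
\begin{equation}\label{C0}
\|\varphi\|_{L^\infty(M)}+\|F\|_{L^\infty(M)}\leq C .
\end{equation}
In particular $C^{-1}\Omega\leq d\mu\leq C\Omega$. The second is the Sobolev inequality of Guo-Phong-Song-Sturm \cite{GPSS}. It states that for all K\"ahler metrics $\omega$ with $[\omega]\cdot[\omega_0]^{n-1}\leq A$ and $A^{-1}\Omega\leq d\mu\leq A\Omega$,
\[
\|w\|^2_{L^{2q}(\mu)}\leq C\int(|\nabla w|^2+w^2)\,d\mu ,
\]
where $q>1$ and $C$ depend only on $M,\omega_0,\Omega$ and $A$. Let $P_s=e^{s\Delta}$. The Sobolev inequality has three standard consequences \cite{SC}, all uniform in $t$.
\begin{itemize}
\item[(S1)] There is $p_0$ such that $w\geq0$ and $\Delta w\geq-Vw$ imply $\sup w\leq C\int w\,d\mu$, with $C$ depending on $\|V\|_{L^{p_0}(\mu)}$.
\item[(S2)] $\|P_sw\|_{L^\infty}\leq C(s)\int|w|\,d\mu$ for $s>0$.
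\item[(S3)] Every ball of radius $r\leq1$ has $\mu$-measure at least $cr^{2q/(q-1)}$.
\end{itemize}

We compute in unitary frames and sum over repeated indices. Let $\Phi^a_i$ and $\Phi^a_{ik}=\Phi^a_{ki}$ be the components of $\partial\Phi$ and $\nabla\partial\Phi$, for $\Phi$ viewed as a map to $\mathbb P^N$. Then $\chi_{i\bar j}=\Phi^a_i\overline{\Phi^a_j}$ and $h_i=\Phi^a_{ik}\overline{\Phi^a_k}$. The Chern-Lu formula and \eqref{basic} give
\begin{equation}\label{CL}
\Delta h\geq|\nabla\partial\Phi|^2-F_{i\bar j}\chi_{j\bar i}-Ch^2,\qquad |\nabla h|\leq\sqrt h\,|\nabla\partial\Phi| .
\end{equation}

\begin{lem}\label{Lp}
For each $p\geq1$ we have $\int H^p\,d\mu\leq C_p$.
\end{lem}

{\bf Proof.} We first write the term $F_{i\bar j}\chi_{j\bar i}$ as a divergence. Put
\[
\vartheta_i=H_i/H,\qquad E^a_{ik}=\Phi^a_{ik}-\vartheta_i\Phi^a_k,\qquad \xi_i=H^{-1}\chi_{i\bar j}F_j .
\]
Then $|\xi|\leq|\nabla F|$ and $|E|^2=|\nabla\partial\Phi|^2-(H+1)|\vartheta|^2$. So \eqref{CL} gives
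\begin{equation}\label{logH}
\Delta\log H\geq H^{-1}\big(|E|^2+|\vartheta|^2-F_{i\bar j}\chi_{j\bar i}\big)-CH .
\end{equation}
Since $\chi$ is closed, $\chi_{i\bar j,\bar i}=h_{\bar j}$, and therefore
\begin{equation}\label{div}
\operatorname{div}\xi:=\re\xi_{i,\bar i}=H^{-1}F_{i\bar j}\chi_{j\bar i}+H^{-1}\re\Big(F_j\,\overline{(H\vartheta_j-\chi_{j\bar i}\vartheta_i)}\Big).
\end{equation}
The symmetry of $\Phi^a_{ik}$ implies $(E^a_{ik}-E^a_{ki})\overline{\Phi^a_k}=\chi_{i\bar k}\vartheta_k-h\vartheta_i$. Hence the vector $H\vartheta_j-\chi_{j\bar i}\vartheta_i$ has norm at most $|\vartheta|+2\sqrt h|E|$. Adding \eqref{logH} and \eqref{div}, and using the Cauchy-Schwarz inequality, we obtain
\[
\Delta\log H+\operatorname{div}\xi\geq-|\nabla F|^2-CH .
\]
By \eqref{basic} and \eqref{C0}, we have $\Delta F^2\geq2|\nabla F|^2-CH$ and $\Delta(-\varphi)\geq H-n-1$. Let $G=\log H+pF^2-A\varphi$. For $A=A(p)$ large,
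\[
\Delta G+\operatorname{div}\xi\geq p|\nabla F|^2+H-C_p .
\]
On the other hand, integration by parts gives
\[
\int e^{pG}(\Delta G+\operatorname{div}\xi)\,d\mu=-p\int e^{pG}\big(|\nabla G|^2+\re\xi_iG_{\bar i}\big)d\mu\leq\frac p4\int e^{pG}|\nabla F|^2d\mu .
\]
Thus $\int e^{pG}(H-C_p)d\mu\leq0$. By \eqref{C0}, $e^{pG}$ is comparable to $H^p$, so $\int H^{p+1}d\mu\leq C_p\int H^pd\mu$. H\"older's inequality finishes the proof.\QEDB

{\bf Proof of Theorem \ref{aux}.} The Bochner formula reads
\[
\Delta|\nabla F|^2=|F_{ik}|^2+|F_{i\bar k}|^2+R_{i\bar j}F_{\bar i}F_j+2\re(\Delta F)_iF_{\bar i}.
\]
Insert \eqref{basic}. With the weight $e^{F/2}$ the terms $F_{i\bar j}F_{\bar i}F_j$ cancel, as in \cite{CC}:
\begin{align*}
e^{-F/2}\Delta\big(e^{F/2}|\nabla F|^2\big)={}&\big|F_{ik}+\tfrac12F_iF_k\big|^2+|F_{i\bar k}|^2-\chi_{i\bar j}F_{\bar i}F_j\\
&+\tfrac12|\nabla F|^2\Delta F-2\re h_iF_{\bar i}.
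\end{align*}
By \eqref{C0} and \eqref{CL},
\[
2e^{F/2}|\nabla h||\nabla F|\leq|\nabla\partial\Phi|^2+Ch|\nabla F|^2,\qquad
|F_{i\bar j}\chi_{j\bar i}|\leq\tfrac12e^{F/2}|F_{i\bar j}|^2+Ch^2 .
\]
Therefore $Q=e^{F/2}|\nabla F|^2+H$ satisfies
\begin{equation}\label{Q}
\Delta Q\geq c|F_{i\bar j}|^2-CHQ .
\end{equation}
Since $\int|\nabla F|^2d\mu=\int F(R+h)d\mu\leq C$, we have $\int Q\,d\mu\leq C$. Lemma \ref{Lp} and (S1) now give $Q\leq C$, which proves the first two bounds in \eqref{aux1}.

By \eqref{basic} and \eqref{Q}, it follows that $\Delta Q\geq c|\Ric|^2-C$. As $1\leq Q\leq C$ and $\Delta Q^2=2Q\Delta Q+2|\nabla Q|^2$, a fixed large multiple of $Q^2$ has the properties required of $\Psi$.\QEDB

Next we use $\Psi$ to absorb the Ricci curvature along the heat flow.

\begin{pro}\label{heat}
There are $s_0,C>0$ such that, for every Lipschitz function $f$ on $M$ and $0<s\leq s_0$,
\[
|\nabla P_sf|^2\leq e^{C\sqrt s}\,P_s\big(|\nabla f|^2\big).
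\]
\end{pro}

{\bf Proof.} By approximation in $W^{1,2}$ we may assume that $f$ is smooth. Let $w=P_sf$, $I=|\nabla w|^2$ and $T^2=|w_{ik}|^2+|w_{i\bar k}|^2$. Then $(\partial_s-\Delta)I\leq-T^2+|\Ric|I$ and $|\nabla I|\leq\sqrt{2I}\,T$. Let $0<\varepsilon\leq\min\{1,c/2\}$, with $c$ as in \eqref{aux2}. Then
\begin{align*}
e^{-\varepsilon\Psi}(\partial_s-\Delta)\big(e^{\varepsilon\Psi}I\big)&\leq-T^2+2\varepsilon\sqrt{2I}\,T|\nabla\Psi|+\big(|\Ric|-\varepsilon\Delta\Psi\big)I\\
&\leq\big(|\Ric|-\varepsilon|\Ric|^2+(2\varepsilon^2-c\varepsilon)|\nabla\Psi|^2+C\varepsilon\big)I\leq\frac C\varepsilon I .
\end{align*}
The maximum principle gives $I\leq e^{C\varepsilon+Cs/\varepsilon}P_s(|\nabla f|^2)$. Take $\varepsilon=\sqrt s$.\QEDB

\section{The convergence of the metrics away from the singular fibres}

In this section and the next, estimates are over compact subsets of $B^\circ$, and constants may depend on the subset. By \eqref{aux1}, every $\zeta\in C^\infty(B^\circ)$ satisfies $|\nabla\zeta|+|\Delta\zeta|\leq C$ locally. Define
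\[
\underline\varphi(b)=\frac1{V_0}\int_{M_b}\varphi\,\omega_0^m,\qquad \psi=\frac{\varphi-\underline\varphi}t,\qquad\underline\omega=\chi+\ddb\underline\varphi .
\]
If $m=0$, the fibres are points and $\psi=0$. In all cases
\begin{equation}\label{push}
\omega=\underline\omega+t\omega_0+t\ddb\psi,\qquad\underline\omega=V_0^{-1}\Phi_*\big((\omega-t\omega_0)\wedge\omega_0^m\big).
\end{equation}

\begin{lem}\label{equiv}
Locally over $B^\circ$ we have
\[
|\psi|\leq C,\qquad C^{-1}(\chi+t\omega_0)\leq\omega\leq C(\chi+t\omega_0),\qquad-Ct\chi\leq\underline\omega\leq C\chi .
\]
\end{lem}

{\bf Proof.} The lower bound for $\underline\omega$ follows from \eqref{push}. On a fibre,
\[
\frac{(\omega_0+\ddb\psi)^m}{\omega_0^m}=\frac{\omega^m\wedge\chi^\kappa}{t^m\omega_0^m\wedge\chi^\kappa}\leq\frac{Ch^\kappa\omega^n}{t^m\omega_0^m\wedge\chi^\kappa}\leq C .
\]
Since $\psi$ has zero fibre averages, Yau's $L^\infty$-estimate \cite{Y} on the fibres gives $|\psi|\leq C$.

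The Chern-Lu inequality and \eqref{push} give
\[
\Delta\log h_0\geq-|\Ric|-Ch_0/t,\qquad\Delta(-\psi)\geq(h_0-C)/t .
\]
Let $\zeta\in C_c^\infty(B^\circ)$ with $0\leq\zeta\leq1$, and put $G=\log h_0-A\psi+\Psi+2\log\zeta$. For $A$ large, \eqref{aux2} yields
\[
\Delta G\geq(h_0-C)/t-C\zeta^{-2}.
\]
At the maximum point of $G$ we get $\zeta^2h_0\leq C$. As $\psi$ and $\Psi$ are bounded, the same bound holds everywhere. Together with $h\leq C$, this is the lower bound for $\omega$. The upper bound follows because $\omega^n\leq C(\chi+t\omega_0)^n$ locally, and \eqref{push} then bounds $\underline\omega$ from above.\QEDB

\begin{pro}\label{pot}
Both $\varphi$ and $F$ converge to $\varphi_\can$ locally uniformly on $M^\circ$.
\end{pro}

{\bf Proof.} By Lemma \ref{equiv}, $\underline\varphi$ is locally bounded in $C^{1,\alpha}$ and $\varphi-\underline\varphi=O(t)$. By \eqref{aux1} and Lemma \ref{equiv}, $F$ is locally uniformly Lipschitz for $\omega_0$, with oscillation $O(\sqrt t)$ on the fibres. So every sequence $t\to0$ has a subsequence along which $\varphi\to\varphi_*$ and $F\to F_*$ locally uniformly. Here $\varphi_*$ and $F_*$ are bounded continuous functions on $B^\circ$, and $\varphi_*$ is $\chi$-plurisubharmonic. We work along this subsequence.

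Let $\tilde\omega=\underline\omega+t\omega_0$ and $\zeta\in C_c^\infty(B^\circ)$. For $j=0,1$, integration by parts gives
\[
\int\zeta\,(t\omega_0)^j\wedge(\omega^{n-j}-\tilde\omega^{n-j})=\sum_{a+b=n-j-1}\int t\psi\,\ddb\zeta\wedge(t\omega_0)^j\wedge\omega^a\wedge\tilde\omega^b .
\]
This is $O(t^{m+1})$, since every $(1,1)$-form on the right lies between $\pm C(\chi+t\omega_0)$. Expand the powers of $\tilde\omega$, using $\underline\omega^{\kappa+1}=0$ and $n\binom{n-1}\kappa=m\binom n\kappa$. We obtain
\begin{gather}
\int\zeta e^F\Omega=\binom n\kappa V_0\int_{B^\circ}\zeta\,\underline\omega^\kappa+O(t),\label{w1}\\
\int\zeta h_0\,d\mu=m\int\zeta\,d\mu+O(t).\label{w2}
\end{gather}
A computation in cohomology shows that $c_t:=\int h_0\,d\mu=m+O(t)$.

By \eqref{basic}, the function $u=F-\varphi$ satisfies $\Delta u=h_0-c_t$. Hence
\begin{equation}\label{energy}
\int|\nabla u|^2d\mu=-\int u\,(h_0-c_t)\,d\mu .
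\end{equation}
Given $\delta>0$, choose $\zeta_0\in C_c^\infty(B^\circ)$ with $0\leq\zeta_0\leq1$ and $\int(1-\zeta_0)\Omega\leq\delta$. Then choose $\zeta\in C_c^\infty(B^\circ)$ with $|\zeta-\zeta_0(F_*-\varphi_*)|\leq\delta$. On the right of \eqref{energy}, write
\[
u=\zeta+(\zeta_0u-\zeta)+(1-\zeta_0)u .
\]
The first term contributes $O(t)$ by \eqref{w2}. The second contributes at most $C\delta$ for small $t$. The third contributes at most $C\delta+O(t)$, because $u$ is bounded and \eqref{w2} gives
\[
\int(1-\zeta_0)h_0\,d\mu=m\int(1-\zeta_0)\,d\mu+O(t).
\]
Thus $\int|\nabla u|^2d\mu\to0$. Since $\omega\leq C\omega_0$ locally and $B^\circ$ is connected, $F_*-\varphi_*$ is constant. Our normalization $\int u\,d\mu=0$ forces this constant to be zero.

Now let $t\to0$ in \eqref{w1}. The Monge-Amp\`ere operator is continuous under locally uniform convergence, so $\varphi_*$ solves \eqref{ST}. It extends to a bounded $\chi$-plurisubharmonic function on the normal variety $B$. By uniqueness, $\varphi_*=\varphi_\can$.\QEDB

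Let $\omega_\SF=\omega_0+\ddb\rho$ be the semi-flat form on $M^\circ$. Here $\rho$ is smooth, has zero fibre averages, and is chosen so that $\omega_\SF$ restricts to a Ricci-flat metric on each fibre. Equation \eqref{ST} is then equivalent to $\binom n\kappa\omega_\can^\kappa\wedge\omega_\SF^m=e^{\varphi_\can}\Omega$. Put
\[
\hat\omega=\omega_\can+t\omega_\SF,\qquad v=\varphi-\varphi_\can-t\rho,\qquad f=\log\frac{\omega^n}{\hat\omega^n}.
\]
Locally and for small $t$, the form $\hat\omega$ is a K\"ahler metric uniformly equivalent to $\omega$. Moreover
\begin{equation}\label{vf}
\omega=\hat\omega+\ddb v,\qquad f=F-\varphi_\can-e_t,
\end{equation}
where $e_t(x)$ is smooth in $(x,t)$ up to $t=0$ and $e_0=0$. By Proposition \ref{pot}, $v\to0$ and $f\to0$ locally uniformly.

\begin{lem}\label{tau}
Locally uniformly on $M^\circ$, we have $\tau:=\tr_\omega\omega_\can\leq\kappa+o(1)$.
\end{lem}

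{\bf Proof.} Let $\lambda_i\in[C^{-1},C]$ be the eigenvalues of $\omega$ with respect to $\hat\omega$. Then
\[
c|\omega-\hat\omega|^2_{\hat\omega}\leq\sum_i(\lambda_i-1-\log\lambda_i)=\Delta_{\hat\omega}v-f .
\]
Integrate against $t^{-m}\zeta\hat\omega^n$ with $0\leq\zeta\in C_c^\infty(B^\circ)$, and move the Laplacian onto $\zeta$. We find that $|\omega-\hat\omega|_{\hat\omega}\to0$ in $L^2_{loc}(M^\circ,\Omega)$. Since $\tr_{\hat\omega}\omega_\can=\kappa+O(t)$, it follows that $\tau\to\kappa$ in $L^1_{loc}$.

The Chern-Lu formula gives $\Delta\tau\geq-C|\Ric|-C$ locally. By \eqref{aux2},
\[
\Delta(\tau+\varepsilon\Psi)\geq-C/\varepsilon\qquad(0<\varepsilon<1).
\]
Fix a compact set $K\subset B^\circ$ and an open set $U$ with $K\subset U\Subset B^\circ$. Choose a smooth function $\zeta\geq0$ on $B^\circ$, independent of $t$, which vanishes on $K$ and exceeds $\tau$ near $\partial U$. Define
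\[
w=\max\{\tau-\kappa+\varepsilon(\Psi-\sup\Psi)-\zeta,\,0\}
\]
on $\Phi^{-1}(U)$, and extend it by zero. Then $\Delta w\geq-C/\varepsilon$ weakly on $M$, and $\int w\,d\mu\to0$. By (S2),
\[
w\leq P_sw+\frac{Cs}\varepsilon\leq C(s)\int w\,d\mu+\frac{Cs}\varepsilon .
\]
Letting $t\to0$ and then $s\to0$ shows that $\sup w\to0$. Hence $\tau\leq\kappa+C\varepsilon+o(1)$ over $K$, for every $\varepsilon$.\QEDB

\begin{pro}\label{unif}
$|\omega-\hat\omega|_{\hat\omega}\to0$ locally uniformly on $M^\circ$.
\end{pro}

{\bf Proof.} Suppose that $|\omega-\hat\omega|_{\hat\omega}(x_j)\geq\delta>0$, where $t=t_j\to0$ and $\Phi(x_j)\to b\in B^\circ$. Let $Y=M_b$ and $\omega_Y=\omega_\SF|_Y$. Take coordinates on $B^\circ$ near $b$ in which $\omega_\can(b)$ is the Euclidean form $\omega_\euc$. Centre them at $\Phi(x_j)$ and dilate them by $t_j^{-1/2}$. The resulting complex manifolds converge smoothly on compact sets to $\mathbb C^\kappa\times Y$, with
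\[
t^{-1}\hat\omega\to\omega_\euc+\omega_Y,\qquad t^{-1}\omega_\can\to\omega_\euc .
\]

In holomorphic charts of unit size, $t^{-1}\omega$ is uniformly equivalent to the Euclidean metric. So it has bounded local potentials with bounded Laplacian. Its determinant is uniformly Lipschitz by \eqref{aux1}. The interior $C^{2,\alpha}$-estimate of Y. Wang \cite{Wa} applies under these hypotheses and bounds $t^{-1}\omega$ in $C^\alpha_{loc}$. A subsequence therefore converges locally uniformly to a H\"older continuous metric $\omega_\infty\neq\omega_\euc+\omega_Y$. By \eqref{vf} and Lemma \ref{tau},
\begin{equation}\label{lim}
\omega_\infty^n=(\omega_\euc+\omega_Y)^n,\qquad\tr_{\omega_\infty}\omega_\euc\leq\kappa .
\end{equation}

By \eqref{push},
\[
t^{-1}\omega=t^{-1}\underline\omega+\omega_\SF+\ddb(\psi-\rho).
\]
The first term is a bounded form on the dilated base. The function $\psi-\rho$ is bounded and has zero fibre averages. Passing to a further subsequence, we get
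\[
\omega_\infty=\beta+\omega_Y+\ddb\psi_\infty ,
\]
where $\beta$ is a form on $\mathbb C^\kappa$ and $\psi_\infty$ has zero fibre averages. By Schauder theory on the fibres, $\psi_\infty$ is $C^{2,\alpha}$ on each of them.

The arithmetic-geometric mean inequality and \eqref{lim} give
\[
\binom n\kappa\omega_\infty^m\wedge\omega_\euc^\kappa\leq\Big(\frac{\tr_{\omega_\infty}\omega_\euc}\kappa\Big)^\kappa\omega_\infty^n\leq\binom n\kappa\omega_Y^m\wedge\omega_\euc^\kappa .
\]
Thus $(\omega_Y+\ddb\psi_\infty)^m\leq\omega_Y^m$ on each fibre. Both sides have the same integral, so they are equal, and Calabi's uniqueness theorem gives $\psi_\infty=0$. Now \eqref{lim} says that $\beta^\kappa=\omega_\euc^\kappa$ and $\tr_\beta\omega_\euc\leq\kappa$. Hence $\beta=\omega_\euc$, a contradiction.\QEDB

\section{The higher order estimates}

We measure the components of $\omega-\hat\omega$ in the collapsing metric, but we differentiate them with respect to a fixed metric.

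Fix $b\in B^\circ$, and let $Y,\omega_Y,\omega_\euc$ be as in the last proof. Let $z$ be the coordinates centred at $b$, and put $U_r=\{|z|<r\}$. Over a fixed ball, identify $M$ smoothly with the product of the ball and $Y$, so that $\Phi$ is the first projection and the identification is the identity over $b$. All derivatives and norms in this section refer to $\omega_\euc+\omega_Y$. We write $\|\cdot\|_k$ for the $W^{k,2}$-norm on $\mathbb C^\kappa\times Y$, and $\|\cdot\|_{k,r}$ for that on $U_r\times Y$. Define
\begin{gather*}
Dw=(\nabla_zw,\ t^{-1/2}\nabla_Yw),\qquad L=-D^*D=\Delta_z+t^{-1}\Delta_Y,\\
D^2w=(\nabla_z^2w,\ t^{-1/2}\nabla_z\nabla_Yw,\ t^{-1}\nabla_Y^2w,\ t^{-1}\nabla_Yw).
\end{gather*}
Constants denoted by $A_k$ depend only on $k$, $\kappa$ and $(Y,\omega_Y)$.

\begin{lem}\label{model}
Let $0<t\leq1$ and $w\in C_c^\infty(\mathbb C^\kappa\times Y)$. Then for $k\geq0$,
\begin{equation}\label{M1}
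\|D^2w\|_k\leq A_k\|Lw\|_k .
\end{equation}
If $k\geq1$ and $Lw=D^*\xi+g$, then
\begin{equation}\label{M2}
\|Dw\|_k\leq A_k\big(\|\xi\|_k+\|g\|_{k-1}+\|w\|_k\big).
\end{equation}
\end{lem}

{\bf Proof.} Take the Fourier transform in $z$, with dual variable $\nu$, and expand in eigenfunctions of $-\Delta_Y$, with eigenvalues $\lambda$. The norm $\|w\|_k$ is equivalent to $\|\Lambda^kw\|_0$, where $\Lambda^2=1-\Delta_z-\Delta_Y$. By elliptic theory on $Y$, the operators $\nabla_Y$ and $\nabla_Y^2$ are controlled in these norms by the multipliers $\sqrt\lambda$ and $\lambda$. Also $\sqrt\lambda\leq C\lambda$, because the nonzero eigenvalues are bounded below. The multiplier of $-L$ is $|\nu|^2+\lambda/t$. It dominates $|\nu|^2$, $|\nu|\sqrt{\lambda/t}$ and $\lambda/t$, which proves \eqref{M1}.

Define $\Lambda$ on one-forms by means of the Hodge Laplacian. It then commutes with $D$. Pairing the equation $Lw=D^*\xi+g$ with $\Lambda^{2k}w$ gives
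\[
\|Dw\|_k^2\leq A_k\big(\|\xi\|_k\|Dw\|_k+\|g\|_{k-1}\|w\|_{k+1}\big).
\]
Since $\|w\|_{k+1}\leq A_k(\|Dw\|_k+\|w\|_k)$, we obtain \eqref{M2}.\QEDB

We now express the cscK equation through these operators. Let $\Theta$ act on tangent vectors by $1$ on the base factor and by $t^{-1/2}$ on $Y$. For a two-form $\alpha$ put $\alpha^\Theta=\alpha(\Theta\cdot,\Theta\cdot)$. Call a tensor \emph{regular} if it is smooth in the point and in $\sqrt t$, up to $t=0$. It may also depend smoothly on
\[
W=(\ddb v)^\Theta .
\]
By Proposition \ref{unif}, $\|W\|_{L^\infty}\to0$.

Because $\Phi$ is holomorphic, the complex structure of $M$ has the form $J=J_\euc+J_z+\mathfrak b$. Here $J_z$ is the complex structure of the fibre over $z$, and $\mathfrak b$ maps base vectors to vertical ones. Hence $\Theta^{-1}J\Theta=J_\euc+J_z+\sqrt t\,\mathfrak b$ is regular, and so is $\hat\omega^\Theta$. At $(z,t)=(0,0)$ they reduce to the product K\"ahler structure.

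Next, expand $2\ddb v=-d(dv\circ J)$.
\begin{itemize}
\item The base component is that of $2\sqrt{-1}\partial_z\bar\partial_zv$, plus terms linear in $\nabla_z\nabla_Yv$ and $\nabla_Yv$.
\item The mixed component is linear in $\nabla_z\nabla_Yv$, $\nabla_Y^2v$ and $\nabla_Yv$.
\item The vertical component is $2\ddb$ of the restriction of $v$ to the fibre.
\end{itemize}
All coefficients are smooth and independent of $t$. It follows that
\[
W=\mathcal A\cdot D^2v,\qquad\Delta_{\hat\omega}v=Lv+\mathcal E\cdot D^2v,
\]
where $\mathcal A$ and $\mathcal E$ are regular, do not depend on $W$, and $\mathcal E=0$ at $(z,t)=(0,0)$. Expanding $f=\log\big((\hat\omega^\Theta+W)^n/(\hat\omega^\Theta)^n\big)$ in $W$, we get
\begin{equation}\label{E1}
Lv=f-\mathcal E\cdot D^2v+\mathcal N(W),
\end{equation}
where $\mathcal N$ is regular and vanishes to second order at $W=0$.

The second equation in \eqref{cscK} has the weak form
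\[
\int\langle\nabla F,\nabla\phi\rangle_\omega\,\omega^n=\int(R+h)\phi\,\omega^n .
\]
After division by a constant multiple of $t^m$, it becomes $D^*(a(W)DF)=\gamma(W)$. Here $a$ and $\gamma$ are regular, and $a$ is the identity at $(z,t,W)=(0,0,0)$. Thus
\begin{equation}\label{E2}
LF=D^*\xi-\gamma(W),\qquad\xi=(a(W)-1)DF .
\end{equation}
By \eqref{aux1} and Lemma \ref{equiv}, $\|DF\|_{L^\infty}\leq C$.

\begin{pro}\label{high}
For every $k\geq0$ there are $r_k,t_k,C_k>0$ such that
\[
\|D^2v\|_{k,r_k}+\|DF\|_{k,r_k}\leq C_k\qquad\text{for }0<t\leq t_k .
\]
\end{pro}

{\bf Proof.} We use two standard tools. The first consists of Moser's inequalities on $U_r\times Y$ \cite[Chapter 13, \S3]{Ta}:
\[
\|w_1w_2\|_k\leq C\big(\|w_1\|_{L^\infty}\|w_2\|_k+\|w_1\|_k\|w_2\|_{L^\infty}\big),\qquad\|\mathcal G(W)\|_k\leq C\|W\|_k ,
\]
where $\mathcal G$ is regular, $\mathcal G(0)=0$ and $\|W\|_{L^\infty}$ is small. Their constants are uniform for $r\in[\bar r/2,\bar r]$ once $\bar r$ is fixed. The second is the iteration lemma \cite[Lemma V.3.1]{Gi}. It says that if a bounded function $X\geq0$ satisfies
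\begin{equation}\label{iter}
X(r)\leq\tfrac12X(r')+C(r'-r)^{-k-2}\qquad(\bar r/2\leq r<r'\leq\bar r),
\end{equation}
then $X(\bar r/2)$ is bounded in terms of $C$, $k$ and $\bar r$.

We argue by induction on $k$. On a small ball we may assume that
\begin{equation}\label{ind}
\|v\|_{k+1}+\|F\|_k+\|D^2v\|_{k-1}+\|DF\|_{k-1}\leq C .
\end{equation}
For $k=0$ the last two terms are omitted, and the bound holds because $v$, $F$ and $|\ddb v|_{\omega_0}$ are bounded. Let $U_{\bar r}$ be contained in this ball. For $\bar r/2\leq r<r'\leq\bar r$, take a cut-off function $\eta(z)$ which equals $1$ on $U_r$, is supported in $U_{r'}$, and satisfies $|\nabla^j\eta|\leq C(r'-r)^{-j}$. Below, $C$ may depend on $\bar r$, but $A_k$ and $C_0$ do not.

{\it Step 1.} Let $X(r)=\|D^2v\|_{k,r}$. Since $\eta$ depends only on $z$,
\[
L(\eta v)=\eta Lv+2\langle\nabla_z\eta,\nabla_zv\rangle+v\Delta_z\eta .
\]
By \eqref{M1}, \eqref{ind} and the Leibniz rule,
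\[
X(r)\leq A_k\|Lv\|_{k,r'}+C(r'-r)^{-k-2}.
\]
We estimate the three terms of \eqref{E1}. By \eqref{vf} and \eqref{ind}, $\|f\|_{k,r'}\leq C$. Since $|\mathcal E|\leq C_0(\bar r+\sqrt t)$, the Leibniz rule and \eqref{ind} give
\[
\|\mathcal E\cdot D^2v\|_{k,r'}\leq A_kC_0(\bar r+\sqrt t)X(r')+C .
\]
Moser's inequalities give
\[
\|\mathcal N(W)\|_{k,r'}\leq C\|W\|_{L^\infty}\|W\|_{k,r'}\leq C\|W\|_{L^\infty}X(r').
\]
Choose first $\bar r$ and then $t$ small. Then \eqref{iter} holds. For each $t$ the function $X$ is bounded, as $v$ is smooth. So $\|D^2v\|_{k,\bar r/2}\leq C$.

{\it Step 2.} For $k=0$ the bound for $DF$ is already known, so let $k\geq1$. Replace $\bar r$ by a smaller radius, on which $\|W\|_k\leq C$ by Step 1. Now let $X(r)=\|DF\|_{k,r}$. Split
\[
a(W)-1=(a(0)-1)+(a(W)-a(0)).
\]
The first term is regular and at most $C_0(\bar r+\sqrt t)$ in size. The second is $O(\|W\|_{L^\infty})$ in $L^\infty$ and bounded in $W^{k,2}$. Since $DF$ is bounded in $L^\infty$,
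\[
\|\xi\|_{k,r'}\leq\big(A_kC_0(\bar r+\sqrt t)+C\|W\|_{L^\infty}\big)X(r')+C,\qquad\|\xi\|_{k-1,r'}\leq C .
\]
By \eqref{E2}, $L(\eta F)=D^*(\eta\xi)+g$ with
\[
g=\langle D\eta,\xi\rangle-\eta\gamma(W)+2\langle\nabla_z\eta,\nabla_zF\rangle+F\Delta_z\eta .
\]
Here $\|g\|_{k-1}\leq C(r'-r)^{-k-1}$ by \eqref{ind}. So \eqref{M2} again gives \eqref{iter}, once $\bar r$ and then $t$ are small. This bounds $\|DF\|_{k,\bar r/2}$.

Finally, $D^2v$ controls the ordinary Hessian of $v$, and $DF$ controls the ordinary gradient of $F$. Hence \eqref{ind} holds for $k+1$ on the smaller ball.\QEDB

\section{Proof of Theorem \ref{main}}

{\bf Proof of (1).} Fix $b\in B^\circ$ and $k\geq0$. By Proposition \ref{high} and the Sobolev embedding theorem, $W$ and $F$ are bounded in $C^{k+1}$ near $M_b$ for small $t$. We know that $W\to0$ and $F\to\varphi_\can$ uniformly there, so they converge in $C^k$.

The base, mixed and vertical components of $\omega-\hat\omega$ are those of $W$ multiplied by $1$, $\sqrt t$ and $t$ respectively. Hence $\omega\to\omega_\can$ near $M_b$, and $t^{-1}\omega|_{M_b}\to\omega_\SF|_{M_b}$, both in $C^k$. Also $\Ric(\omega)=-\chi-\ddb F\to-\omega_\can$ in $C^{k-2}$ when $k\geq2$. A finite covering gives the convergence on any compact subset of $M^\circ$.\QEDB

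Let $d_t$ be the distance function of $\omega_t$. The main point in (2) is that paths passing near the singular fibres are not short cuts.

\begin{pro}\label{dist}
$d_t(x,y)\to d_\can(\Phi(x),\Phi(y))$ locally uniformly on $M^\circ\times M^\circ$.
\end{pro}

{\bf Proof.} Since $\omega\leq C\omega_0$ locally, the functions $d_t$ are locally equicontinuous. So it suffices to fix $x$ and $y$. Put $\ell=d_\can(\Phi(x),\Phi(y))$.

Every smooth path in $B^\circ$ from $\Phi(x)$ to $\Phi(y)$ lifts to a path from $x$ to $y$, because $\Phi$ is a proper submersion over $B^\circ$ with connected fibres. By (1), the $\omega$-length of the lift tends to the $\omega_\can$-length of the path. Hence $\limsup d_t(x,y)\leq\ell$.

For the reverse inequality we first construct cut-off functions. If $S$ is empty, take $\eta_j=1$ below. Otherwise choose homogeneous polynomials $p_i$ of a common degree $e$ whose common zero set in $\mathbb P^N$ is $S$. Put $\sigma=\log(\sum|p_i|^2/|w|^{2e})$, where $w$ denotes homogeneous coordinates, and scale the $p_i$ so that $\sigma\leq0$. Then $\Delta\sigma\geq-Ch\geq-C$ on $M^\circ$.

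Let $\theta$ be a smooth convex function which is constant on $(-\infty,-3]$, has bounded derivative, and satisfies $\theta''\geq1$ on $[-2,-1]$. The identity $\int\Delta\big(\theta(\sigma/j)\big)d\mu=0$ gives
\[
j^{-2}\int_{\{-2j\leq\sigma\leq-j\}}|\nabla\sigma|^2d\mu\leq C/j .
\]
Composing $\sigma/j$ with a fixed cut-off function, we obtain $\eta_j\in C_c^\infty(B^\circ)$ such that
\begin{equation}\label{cut}
0\leq\eta_j\leq1,\qquad\eta_j=1\text{ on }\{\sigma\geq-j\},\qquad\int|\nabla\eta_j|^2d\mu\leq C/j,
\end{equation}
uniformly in $t$.

Let $\varrho=\min\{d_\can(\Phi(x),\cdot),\ell\}$ and $f_j=\eta_j\varrho$. This is a Lipschitz function on $M$. By Proposition \ref{unif}, $\omega_\can\leq(1+o(1))\omega$ on the support of $\eta_j$. Fix $0<\delta<1$. For each $j$ and all sufficiently small $t$, we then have
\begin{equation}\label{gradf}
|\nabla f_j|^2\leq1+\delta+C_\delta|\nabla\eta_j|^2\quad\text{almost everywhere.}
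\end{equation}
We run the heat flow from $f_j$. Proposition \ref{heat}, (S2), \eqref{cut} and \eqref{gradf} give
\begin{equation}\label{lip}
\sup_M|\nabla P_sf_j|^2\leq e^{C\sqrt s}\big(1+\delta+C_\delta C(s)/j\big).
\end{equation}
By the spectral theorem,
\begin{equation}\label{back}
\int|P_sf_j-f_j|^2d\mu\leq s\int|\nabla f_j|^2d\mu\leq C_\delta s .
\end{equation}

Choose neighbourhoods $O_x,O_y\Subset M^\circ$ of $x$ and $y$, independent of $t$, whose $d_t$-diameters are at most $\delta$ and on which $\varrho$ oscillates by at most $\delta$. By \eqref{C0}, their $\mu$-measures are at least some $c_\delta>0$. Now fix the parameters in the following order.
\begin{itemize}
\item Take $s$ so small that $C_\delta s<c_\delta\delta^2$ and $e^{C\sqrt s}\leq1+\delta$.
\item Take $j$ so large that $\eta_j=1$ on $O_x\cup O_y$ and $C_\delta C(s)/j\leq\delta$.
\item Take $t$ so small that \eqref{gradf} holds.
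\end{itemize}
By \eqref{back}, there are points $x'\in O_x$ and $y'\in O_y$ at which $|P_sf_j-\varrho|\leq\delta$. By \eqref{lip}, $P_sf_j$ is $(1+2\delta)$-Lipschitz for $d_t$. Therefore
\[
\ell-4\delta\leq P_sf_j(y')-P_sf_j(x')\leq(1+2\delta)\big(d_t(x,y)+2\delta\big).
\]
Letting $t\to0$ and then $\delta\to0$ gives $\liminf d_t(x,y)\geq\ell$.\QEDB

{\bf Proof of (2).} Fix $0<\delta<1$. Since $d\mu\leq C\Omega$ and $\Phi^{-1}(S)$ has measure zero, there is a compact set $K\subset B^\circ$ such that
\[
\mu\big(M\setminus\Phi^{-1}(K)\big)<c\,\delta^{2q/(q-1)}
\]
for all small $t$, with $c$ as in (S3). Thus $\Phi^{-1}(K)$ is $\delta$-dense in $(M,d_t)$.

For $b\in B^\circ$, apply Proposition \ref{dist} over $K\cup\{b\}$. It gives $d_\can(b,K)\leq\delta$, so $K$ is $\delta$-dense in $Z$. As $\delta$ is arbitrary, the complete space $Z$ is totally bounded, hence compact.

Finally, $\Phi$ maps $\Phi^{-1}(K)$ onto $K$, and by Proposition \ref{dist} it distorts distances there by $o(1)$. Therefore
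\[
\limsup_{t\to0}\,d_{GH}\big((M,d_t),(Z,d_\can)\big)\leq2\delta .
\]
Letting $\delta\to0$ completes the proof of Theorem \ref{main}.\QEDB

\end{document}
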